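\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cyl}{\mathsf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Modular invariance in all genera from Cardy's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a unitary two-dimensional conformal field theory with a unique vacuum, given in the sense of Segal on surfaces of genus zero only. We prove that its amplitudes in every genus are independent of the pants decomposition as soon as its torus partition function is modular invariant. It is even enough that Cardy's high temperature formula holds with coefficient one. The modular covariance of the torus one-point functions, which is a separate family of conditions in the sewing theorem of Sonoda and Moore-Seiberg, is therefore automatic. We also show that such a theory has no proper extension. No rationality is assumed.
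\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A unitary conformal field theory (CFT) in dimension two has a Hilbert space $\cH$, a central charge $c$ and a Hamiltonian $\bH={\bf L}_0+\tilde{\bf L}_0$. In Segal's formulation \cite{Segal}, it assigns an amplitude $\cA(\Sigma)\in\cH^{\otimes n}$ to each surface $\Sigma$ with $n$ parametrised boundary circles, and gluing surfaces corresponds to contracting tensors. The conformal bootstrap \cite{BPZ} builds these amplitudes from those of genus zero, which encode the spectrum and the structure constants. One cuts $\Sigma$ into pieces of genus zero along a family of curves $\bxi$ and contracts the amplitudes of the pieces. The result $\cA_{\bxi}(\Sigma)$ depends a priori on $\bxi$, and the theory is consistent when it does not.

Sonoda \cite{Sonoda} and Moore-Seiberg \cite{MS} reduced consistency to two families of conditions. The first is crossing symmetry on the four-holed sphere, which belongs to the genus zero theory. The second asks that
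\begin{equation}\label{e:Smove}
\cA_a(P)=\cA_b(P)\quad\text{in }\cH
\end{equation}
for each one-holed torus $P$ and each pair of simple closed curves $a,b\subset P$ meeting once. This is the modular covariance of the torus one-point function of every field. Closing the hole of a rectangular torus gives one scalar consequence,
\begin{equation}\label{e:modular}
Z(\beta)=Z(4\pi^2/\beta),\qquad Z(\beta):=\Tr e^{-\beta(\bH-c/12)},
\end{equation}
and letting $\beta\to0$ in \eqref{e:modular} gives Cardy's formula \cite{Cardy}
\[
\Tr e^{-\beta\bH}\sim e^{\pi^2c/(3\beta)}.
\]
The last two statements involve only the spectrum. The Ward identities relate the partition function to the one-point functions of the descendants of the vacuum, but not to those of other primary fields, for which \eqref{e:Smove} is a system of linear equations on the structure constants. The problem we address is whether these equations are an additional constraint on a unitary theory.

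For rational theories they are not. Kong-Runkel \cite{KR} proved that a haploid commutative symmetric Frobenius algebra of maximal dimension in a modular tensor category is modular invariant in the full sense. For completely rational conformal nets, Rehren \cite{Rehren} conjectured that modular invariance of the partition function is equivalent to maximality of the net; see \cite{BKL} for a proof, which rests on the two-interval index of Kawahigashi-Longo-M\"uger \cite{KLM}. Kawahigashi-Longo \cite{KL} identified this index with the constant term in Cardy's formula for modular nets. These arguments use a finite set of sectors and its $S$-matrix. Benedetti, Casini, Kawahigashi, Longo and Mag\'an \cite{BCKLM} argued, from R\'enyi entropies, that modular invariance expresses the completeness of a general CFT, and Xu \cite{Xu} has recently related mutual information to the index of chiral nets.

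Outside the rational setting, Henriques-Tener \cite{HT} construct a genus zero functorial theory from any chiral conformal net. Consistency in all genera is known for specific models, notably Liouville CFT, where it comes from a path integral \cite{GKRV}. To our knowledge, \eqref{e:Smove} has not been derived from \eqref{e:modular} for a general theory.

In this work, we do so. We call \emph{genus zero theory} a family of amplitudes $\cA(\Sigma)\in\cH^{\otimes n}$, for $\Sigma$ of genus zero, which satisfies Segal's axioms, is reflection positive and has a unique vacuum (Definition \ref{d:theory}). We call \emph{planar system} a family $\bxi$ of disjoint curves cutting a surface into pieces of genus zero. Our main result is the following.

\begin{theorem}\label{t:main}
For a genus zero theory, the following are equivalent.\\
1) $\limsup_{\beta\to0}e^{-\pi^2c/(3\beta)}\Tr e^{-\beta\bH}\geq1$.\\
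2) $Z(\beta)=Z(4\pi^2/\beta)$ for all $\beta>0$.\\
3) For every surface $\Sigma$, of any genus and with any number of boundary circles, the amplitude $\cA_{\bxi}(\Sigma)$ is independent of the planar system $\bxi$.\\
When they hold, the theory extends in a unique way to a Segal CFT in all genera.
\end{theorem}

It is deduced from an inequality between the two channels of a torus, which does not require 1). Below, $\Theta$ is the real structure of $\cH$ and square brackets denote contraction.

\begin{theorem}\label{t:positivity}
For a genus zero theory, the limit $\sigma:=\lim_{\beta\to0}e^{-\pi^2c/(3\beta)}\Tr e^{-\beta\bH}$ exists and lies in $[0,1]$. Assume that $\sigma>0$. Let $X$ be a surface of genus zero, and let $X^\#$ be its double along two of its boundary circles, the doubled metric being smooth. Let $b$ be one of these two circles and let $a$ be the double of a simple arc joining them. Then, for every vector $v$ attached to the other boundary circles of $X$,
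\[
\big(\cA_a(X^\#)-\sigma\cA_b(X^\#)\big)[v\otimes\Theta v]\geq0 .
\]
\end{theorem}

Our last result is the implication from modular invariance to maximality in Rehren's conjecture, in Segal's setting and without rationality. A \emph{subtheory} is a closed $\Theta$-invariant subspace $\cH_1\subset\cH$ such that contracting all slots but one of a genus zero amplitude with vectors of $\cH_1$ gives a vector of $\cH_1$.

\begin{theorem}\label{t:maximal}
If a subtheory $\cH_1$ of a genus zero theory satisfies $\limsup_{\beta\to0}e^{-\pi^2c/(3\beta)}\Tr_{\cH_1}e^{-\beta\bH}\geq1$, then $\cH_1=\cH$.
\end{theorem}

The existence of the genus zero amplitudes as Hilbert tensors is a hypothesis of these theorems. We do not derive it from four-point crossing. The left and right central charges are equal, and theories without a vacuum, such as Liouville CFT, are not covered.

The strategy comes from the work of Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite[Section 8 and Appendices B, C]{BGKRX}. To construct the unitary Moore-Seiberg moves on Virasoro conformal blocks, they regard the two sides of a crossing equation as squared norms, and polarise this scalar identity into a linear relation between two pants decompositions. For the S-move, they work on rectangular tori, which have a reflection symmetry. We apply this principle to \eqref{e:modular}. We show that $Z(4\pi^2/\beta)-\sigma Z(\beta)$ is a limit of squared norms, and that the polarised form is $\cA_a(P)-\sigma\cA_b(P)$. In \cite{BGKRX}, polarisation is carried out by holomorphic continuation. Full amplitudes are not holomorphic in the moduli, so we use the Cauchy-Schwarz inequality instead.

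The difficulty is to find the Hilbert space vectors. Reflection positivity is given only for a reflection whose fixed circles are cutting curves, while $a$ crosses the fixed circles of $X^\#$. We therefore attach a long handle to the torus. One half of the resulting genus two surface is a one-holed torus, whose two channels give two vectors of $\cH$. Their scalar products contain traces at very high temperature. In Section \ref{s:limit}, we show that such a trace acts as $\sigma$ times the projection on the vacuum. The required uniform bound follows from an inequality of the form $N^2\leq CN$, obtained by doubling.

Several ingredients have classical sources. The doubling estimate is in the spirit of the multiple reflection bounds of \cite{FILS}, and the limit is identified as in the mean ergodic theorem. For completely rational chiral nets, its counterpart is the uniqueness of the thermal state \cite{CLTW}. The Gram matrix of Section \ref{s:Smove} is modelled on that of the Temperley-Lieb diagrams with four points and loop weight $1/\sigma$, as in \cite{Jones,KLM}. Deducing a relation from a null vector of a gluing pairing is familiar in topological field theory \cite{FKNSWW}.

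\medskip
\textbf{Applications.} To check that a unitary genus zero theory is consistent on all surfaces, it suffices to count its states. The identities for torus one-point functions and genus two partition functions, which are used in \cite{KM,CMM} to study large structure constants, hold in every genus zero theory with a modular invariant spectrum. They cannot exclude any such theory.

\section{Segal amplitudes and planar systems}\label{s:axioms}

In this section, we state the axioms and define the amplitudes $\cA_{\bxi}(\Sigma)$ in higher genus.

\subsection{Notations}
Let $\T$ be the unit circle and $o(z)=1/z$. A \emph{surface} is a compact connected oriented surface $\Sigma$ with a smooth Riemannian metric $g$, each boundary circle being parametrised by a positively oriented diffeomorphism from $\T$. The \emph{mirror} $\overline\Sigma$ has the opposite orientation and its parametrisations are composed with $o$. Curves are smooth, simple, closed and contained in the interior. Cutting along a parametrised curve $\zeta$ creates two boundary circles, parametrised by $\zeta$ and $\zeta\circ o$, and the pieces carry the restricted metric. Discs are closed and have smooth boundary, and $\Sigma\setminus K$ denotes $\Sigma$ with the interior of $K$ removed. For $\omega\in C^\infty(\Sigma,\R)$, set
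\[
\cW(g,\omega):=\frac1{96\pi}\int_\Sigma(|d\omega|_g^2+2K_g\omega)\,{\rm dv}_g+\frac1{24\pi}\int_{\partial\Sigma}k_g\,\omega\,{\rm d}\ell_g,
\]
where $K_g$ is the scalar curvature and $k_g$ the geodesic curvature. This functional is local, and it is additive under cutting.

Let $\cH$ be a separable Hilbert space, with scalar product $\langle\cdot,\cdot\rangle$ antilinear in the first variable, and let $\Theta$ be an antiunitary involution. Tensor products are Hilbert tensor products. We contract slots with the symmetric bilinear form $(u,v):=\langle\Theta u,v\rangle$. For $T\in\cH^{\otimes n}$ and $v\in\cH^{\otimes k}$ attached to $k$ of the slots of $T$, the contraction is written $T[v]$, and $\|T[v]\|\leq\|T\|\|v\|$. In particular, an element of $\cH^{\otimes2}$ is a Hilbert-Schmidt operator.

\subsection{Genus zero theories}
Let $\mathsf d$ be the unit disc, with a fixed rotation invariant conformal metric equal to $|dz|^2/|z|^2$ near $\T$.

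\begin{definition}[\textbf{Genus zero theory}]\label{d:theory}
A genus zero theory of central charge $c$ assigns to each surface $\Sigma$ of genus zero with $n\geq0$ boundary circles a vector $\cA(\Sigma)\in\cH^{\otimes n}$, with one slot for each circle, such that:\\
1) \textbf{Invariance.} $\cA$ is invariant under isometries which preserve the orientation and the parametrisations.\\
2) \textbf{Weyl anomaly.} $\cA(\Sigma,e^\omega g)=e^{c\cW(g,\omega)}\cA(\Sigma,g)$.\\
3) \textbf{Cutting.} If a curve cuts $\Sigma$ into $\Sigma_1$ and $\Sigma_2$, then $\cA(\Sigma)$ is the contraction of $\cA(\Sigma_1)\otimes\cA(\Sigma_2)$ in the two new slots.\\
4) \textbf{Reflection.} $\cA(\overline\Sigma)=\Theta^{\otimes n}\cA(\Sigma)$.\\
5) \textbf{Vacuum.} The flat cylinder of circumference $2\pi$ and length $t$, with its standard parametrisations, has the amplitude $e^{-t(\bH-c/12)}$. Here $\bH\geq0$ is self-adjoint, and its kernel is spanned by the unit vector $\Omega:=\cA(\mathsf d)$. The amplitude of each annulus is an injective operator.
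\end{definition}

These are Segal's axioms in metric form. The condition $\|\Omega\|=1$ is a normalisation, since $\cA(\Sigma)$ may be multiplied by $\lambda^{\chi(\Sigma)}$ with $\lambda>0$. Injectivity holds whenever changes of parametrisation act by unitary operators, because each annulus is conformal to a cylinder. It applies to an annulus read in either direction, so these operators also have dense range.

By 1) and 4), we have $\Theta\Omega=\Omega$. Since $e^{-t\bH}$ is Hilbert-Schmidt for all $t>0$, the spectrum of $\bH$ is discrete, and
\begin{equation}\label{e:gap}
e^{-t\bH}\to\Omega\otimes\Omega\quad\text{in }\cH^{\otimes2},\text{ exponentially fast as }t\to\infty.
\end{equation}

\subsection{Amplitudes in higher genus}
A \emph{planar system} on a surface $\Sigma$ is a finite family $\bxi$ of disjoint curves which cuts $\Sigma$ into pieces of genus zero. It is \emph{fine} if each curve borders two different pieces. For a fine system, we parametrise the curves and contract the amplitudes of the pieces. To see that this makes sense, absorb the pieces one at a time, contracting all common slots at once. Each step is a bilinear map of norm at most one. The order does not matter for finite sums of pure tensors, hence by continuity it never matters.

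\begin{lemma}\label{l:planar}
Let $\bxi$ be a planar system on $\Sigma$. The contraction is the same for all parametrised fine systems containing $\bxi$. Denoting it by $\cA_{\bxi}(\Sigma)$, we have:\\
1) $\cA_{\bxi}(\Sigma)$ is unchanged when disjoint curves are added to $\bxi$, and under isotopies of $\bxi$.\\
2) It satisfies 1), 2) and 4) of Definition \ref{d:theory}.\\
3) If some curves, each in $\bxi$ or disjoint from it, cut $\Sigma$ into $\Sigma_1$ and $\Sigma_2$ and each borders both, then $\cA_{\bxi}(\Sigma)$ is the contraction of the amplitudes of $\Sigma_1$ and $\Sigma_2$ for the induced systems.
\end{lemma}
\begin{proof}
A curve added to a fine system separates the piece which contains it. The new system is thus fine, and it has the same contraction by the cutting axiom. Let $\bxi'$ consist of two close parallel copies of each curve of $\bxi$, one on each side. It is a fine system. Given two fine systems containing $\bxi$, we can take $\bxi'$ disjoint from both, so both have the same contraction as $\bxi'$. Small perturbations of $\bxi$ are also disjoint from $\bxi'$, which gives the invariance under isotopy. The other statements follow from the definition and the additivity of $\cW$.
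\end{proof}

By 1), we may also remove curves, as long as the system remains planar. In genus one, a single non-separating curve $a$ is a planar system, and we write $\cA_a$.

\subsection{Doubling}
Let $\gamma$ be a union of boundary circles of $\Sigma$, and let $\Sigma^\#=\overline\Sigma\cup_\gamma\Sigma$ be the double. It is a Riemann surface in which $\Sigma$ is smoothly embedded, but the doubled metric need not be smooth along $\gamma$.

\begin{lemma}[\textbf{Scalar products as amplitudes}]\label{l:double}
Assume that the doubled metric is smooth outside a compact set $B\subset\gamma$. There is $\omega\in C^\infty(\Sigma)$, supported in an arbitrarily small neighbourhood of $B$, such that $e^\omega g$ doubles to a smooth metric. For this metric on $\Sigma^\#$, for planar systems $\bxi,\bxi'$ on $\Sigma$, and for vectors $v,v'$ attached to the other boundary circles,
\[
\big\langle\cA_{\bxi}(\Sigma)[v],\cA_{\bxi'}(\Sigma)[v']\big\rangle=e^{-2c\cW(g,\omega)}\cA_{\overline{\bxi}\cup\gamma\cup\bxi'}(\Sigma^\#)[\Theta v\otimes v'].
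\]
The same formula holds for the gluing of two surfaces which coincide near $\gamma$.
\end{lemma}
\begin{proof}
Choose a smooth conformal metric $g_1$ on $\Sigma^\#$ and a cutoff $\chi$ equal to $1$ near $B$, both invariant under the reflection. Set $e^\omega g=\chi g_1+(1-\chi)g$ and apply 2) and 3) of Lemma \ref{l:planar}.
\end{proof}

We will use this for families of surfaces in which a neighbourhood of $B$ is fixed. The function $\omega$ and the factor $e^{-2c\cW(g,\omega)}$ are then independent of the parameter of the family.

\section{High temperature limit of one-holed tori}\label{s:limit}

In this section, we study a long flat torus with a fixed hole, cut along its long cycle. Constants denoted by $C$ are independent of the length $t$, which is always taken large.

\subsection{Flat tori with holes}
Let $\cyl=\R\times(\R/2\pi\Z)$, with coordinates $(x,\theta)$ and the flat metric. Set $\cyl_L=\{|x|\leq L\}$ and $M_t=\cyl/(x\sim x+t)$. We write $\cA_h$ for the amplitudes computed with horizontal circles $\{\theta={\rm const}\}$. Two such circles are disjoint, so the choice does not matter. By scaling, a horizontal slab of height $r$ in $M_t$ has the amplitude $e^{-r\bH_t}$, where $\bH_t:=\frac{2\pi}t(\bH-c/12)$. We set
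\begin{equation}\label{e:sigma}
\sigma(t):=e^{-ct/12}\cA_h(M_t)=e^{-ct/12}\Tr e^{-2\pi\bH_t}=e^{-ct/12}Z(4\pi^2/t).
\end{equation}
With $\beta=4\pi^2/t$, the quotient of $\sigma(t)$ by $e^{-\pi^2c/(3\beta)}\Tr e^{-\beta\bH}$ is $e^{\beta c/12}$, which tends to $1$.

A \emph{hole} is a disc $K\subset\cyl$ which misses some horizontal line. Its \emph{width} is the length of its projection on $\R/2\pi\Z$, and is less than $2\pi$. We define two vectors of $\cH$ by
\[
\varphi_t(K):=e^{-ct/12}\cA_h(M_t\setminus K),\qquad
\varphi_\infty(K):=e^{-cL/6}\cA(\cyl_L\setminus K)[\Omega\otimes\Omega],
\]
where $K$ lies in the interior of $\cyl_L$. The second one is independent of $L$ because $\bH\Omega=0$. Both are invariant under translations of $K$, and
\begin{equation}\label{e:fill}
(\varphi_t(K),\cA(K))=\sigma(t),\qquad(\varphi_\infty(K),\cA(K))=1.
\end{equation}
If $K_1,\dots,K_m$ are disjoint discs in the interior of a hole $K$, then
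\begin{equation}\label{e:nested}
e^{-ct/12}\cA_h\big(M_t\setminus\cup_jK_j\big)[v]=\big(\varphi_t(K),\cA(K\setminus\cup_jK_j)[v]\big),
\end{equation}
and the analogous identity holds for $\varphi_\infty$.

We first show that two discs at opposite heights can be brought together.

\begin{lemma}\label{l:two}
Let $0<\delta<\pi/2$, let $E\subset\{|\theta|<\delta\}$ be a disc invariant under $\theta\mapsto-\theta$, and let $E'=E+(0,\pi)$. Let $K'\subset\{|\theta|<2\delta\}$ be a disc containing $E+(0,\delta)$ and $E-(0,\delta)$ in its interior. Then, for all $u,v\in\cH$,
\[
\big|\cA_h(M_t\setminus(E\cup E'))[u\otimes v]\big|\leq Ce^{ct/12}\|\varphi_t(K')\|\,\|u\|\,\|v\|.
\]
\end{lemma}
\begin{proof}
Let $U$ be the Hilbert-Schmidt operator given by the slab $\{|\theta|\leq\delta\}\subset M_t$, with $E$ removed and $u$ inserted. By the reflection axiom, the mirror slab with $\Theta u$ inserted gives $U^*$. Define $V$ in the same way from $E'$ and $v$. With $r=\pi-2\delta$, the quantity to be bounded is
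\[
|\Tr(e^{-r\bH_t}Ue^{-r\bH_t}V)|\leq\|e^{-r\bH_t/2}Ue^{-r\bH_t/2}\|_{\rm HS}\,\|e^{-r\bH_t/2}Ve^{-r\bH_t/2}\|_{\rm HS}.
\]
In an orthonormal eigenbasis of $\bH_t$, with eigenvalues $\lambda_i$, the square of the first factor is
\[
\sum_{i,j}|U_{ij}|^2e^{-r(\lambda_i+\lambda_j)}\leq\tfrac12\Tr(e^{-2r\bH_t}UU^*)+\tfrac12\Tr(e^{-2r\bH_t}U^*U).
\]
Since $2r+4\delta=2\pi$, each trace on the right is the amplitude $\cA_h$ of $M_t$ with the discs $E\pm(0,\delta)$ removed, and with $u$ and $\Theta u$ inserted. By \eqref{e:nested}, it is at most $Ce^{ct/12}\|\varphi_t(K')\|\|u\|^2$. The same applies to $V$.
\end{proof}

\subsection{A uniform bound}
We will cut $M_t$ along a long disc which fills almost all of its upper half. Let $L>1$ and $0<\delta<\pi/2$. A \emph{cap} of size $(L,\delta)$ is a family of discs
\[
F_t=\{(x,\theta)\,|\,1\leq x\leq t-1,\ |\theta-\pi/2|\leq\rho_t(x)\}\subset M_t
\]
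with the following properties. The function $\rho_t$ vanishes at $1$ and $t-1$, takes values in $(0,\pi/2+\delta)$ in between, and equals $\pi/2$ on $[L,t-L]$. Moreover $\rho_t(x)$ and $\rho_t(t-x)$ are independent of $t$ for $x\leq L$. The complement $N_t:=M_t\setminus F_t$ is a one-holed torus. It contains the horizontal circle $\{\theta=-\pi/2\}$.

\begin{lemma}\label{l:complement}
For each cap of size $(L,\delta)$ and each $\delta'\in(\delta,\pi/2)$, there is a hole $K'$ of width less than $4\delta'$ such that
\[
\|\cA_h(N_t)\|^2\leq Ce^{ct/12}\|\varphi_t(K')\|.
\]
\end{lemma}
\begin{proof}
Choose a convex disc $E\subset\{|\theta|<\delta'\}$, invariant under $\theta\mapsto-\theta$, which contains $[-L,L]\times[-\delta,\delta]$ in its interior. Set $E'=E+(0,\pi)$ and $G_t=M_t\setminus(E\cup E')$. The lower half $G_t^-=G_t\cap\{-\pi\leq\theta\leq0\}$ is contained in $N_t$, and its sides on the lines $\theta=0$ and $\theta=-\pi$ lie in $\partial N_t$. The rest of $N_t$ is a topological rectangle $Q$, independent of $t$. Two sides of $Q$ are halves of $\partial E$ and $\partial E'$, and the other two are arcs of $\partial N_t$ around the two ends of the cap.

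The double of $N_t$ is therefore the union of the flat surface $G_t$ and of the double $Q^\#$, which is an annulus glued along $\partial E\cup\partial E'$. The curved part of $\partial N_t$ lies in $Q$, away from $G_t^-$. We can thus apply Lemma \ref{l:double} with a fixed $\omega$ supported in $Q$. The planar system consists of $\partial N_t$ and the circles $\theta=\pm\pi/2$ of $G_t$. Remove $\partial N_t$ from it and add $\partial E$ and $\partial E'$. This gives
\[
\|\cA_h(N_t)\|^2=C\big(\cA_h(G_t),\cA(Q^\#)\big).
\]
Cutting $Q^\#$ into two annuli shows that $\cA(Q^\#)$ is a product of two Hilbert-Schmidt operators. Hence $\cA(Q^\#)=\sum_ju_j\otimes v_j$ with $\sum_j\|u_j\|\|v_j\|<\infty$. We conclude by applying Lemma \ref{l:two}, with $\delta'$ in place of $\delta$, to each term.
\end{proof}

\begin{proposition}[\textbf{Uniform bound}]\label{p:bound}
For each hole $K$, the norm $\|\varphi_t(K)\|$ is bounded as $t\to\infty$. In particular, $\sigma(t)$ is bounded.
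\end{proposition}
\begin{proof}
Suppose that $K$ lies in the interior of a cap $F_t$, at a position independent of $t$. Cutting along $\partial F_t$ gives
\begin{equation}\label{e:cutcap}
(\varphi_t(K),v)=e^{-ct/12}\big(\cA_h(N_t),\cA(F_t\setminus K)[v]\big).
\end{equation}
Double $F_t\setminus K$ along $\partial F_t$. The result has genus zero. It consists of two ends independent of $t$, one containing $K$ and its mirror, joined by a flat cylinder of circumference $2\pi$ and length $t-2L'$, for a fixed $L'$. By Lemma \ref{l:double} and $\bH\geq0$,
\[
\|\cA(F_t\setminus K)[v]\|^2\leq Ce^{ct/12}\|v\|^2.
\]
Together with \eqref{e:cutcap} and Lemma \ref{l:complement}, this yields
\begin{equation}\label{e:square}
\|\varphi_t(K)\|^2\leq C\|\varphi_t(K')\|,
\end{equation}
where $K'$ depends only on the cap and on $\delta'$.

First fix a cap with $\delta<\delta'<\pi/4$, so that $K'$ has width less than $\pi$. Each hole of width less than $\pi$ has a translate in the straight part $\{L<x<t-L,\ 0<\theta<\pi\}$ of this cap. Applying \eqref{e:square} to a translate of $K'$ itself gives $\|\varphi_t(K')\|^2\leq C\|\varphi_t(K')\|$. As this norm is finite, it is at most $C$. By \eqref{e:square} again, the statement holds for all holes of width less than $\pi$.

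Now let $K$ have width $w\in[\pi,2\pi)$. For each $\delta\in((w-\pi)/2,\pi/2)$, a translate of $K$ lies in the interior of some cap of size $(L,\delta)$. Taking $\delta$ and $\delta'$ close to $(w-\pi)/2$, we obtain \eqref{e:square} with a hole $K'$ whose width $w'$ satisfies $2\pi-w'\geq\frac32(2\pi-w)$. After finitely many such steps the width is less than $\pi$. The bound on $\sigma(t)$ follows from \eqref{e:fill}.
\end{proof}

\subsection{Identification of the limit}

\begin{proposition}[\textbf{High temperature limit}]\label{p:limit}
For each hole $K$, the vector $\varphi_t(K)-\sigma(t)\varphi_\infty(K)$ tends weakly to $0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Assume first that $K\subset\{|x|<\ell/2,\ 0<\theta<\pi\}$. By \eqref{e:fill}, each vector is the sum of a multiple of $\cA(K)$ and of a vector $v$ with $(\varphi_\infty(K),v)=0$. It suffices to prove that $(\varphi_t(K),v)\to0$ for such a $v$.

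Fix a cap and an integer $n$. For $1\leq j\leq n$, let $K_j=K+(t/2+j\ell,0)$ and $f_j=\cA(F_t\setminus K_j)[v]$. By translation invariance, \eqref{e:cutcap} holds with each of the vectors $f_j$, hence with their average. Lemma \ref{l:complement} and Proposition \ref{p:bound} then give
\begin{equation}\label{e:average}
|(\varphi_t(K),v)|^2\leq\frac C{n^2}\sum_{j,k=1}^ne^{-ct/12}\langle f_j,f_k\rangle,
\end{equation}
with $C$ independent of $n$.

Let $O$ be $e^{-c\ell/12}$ times the operator given by $\cyl_{\ell/2}\setminus K$ with $v$ inserted. Define $O'$ in the same way from the image of $K$ under $\theta\mapsto-\theta$, with $\Theta v$ inserted. By assumption, $(\Omega,O\Omega)=0$. For $j\neq k$, Lemma \ref{l:double} gives
\[
e^{-ct/12}\langle f_j,f_k\rangle=\big(e_+,e^{-t_1\bH}O_1e^{-(|j-k|-1)\ell\bH}O_2e^{-t_2\bH}e_-\big).
\]
Here $e_\pm$ are fixed vectors coming from the two ends of the cap, $(O_1,O_2)$ is $(O,O')$ or $(O',O)$, and $t_1,t_2\to\infty$ as $t\to\infty$. By \eqref{e:gap}, the right-hand side tends to a fixed constant times $(\Omega,O_1e^{-(|j-k|-1)\ell\bH}O_2\Omega)$. The contribution of the intermediate state $\Omega$ contains the factor $(\Omega,O\Omega)=0$. The limit is thus bounded by $Ce^{-m\ell|j-k|}$, where $m>0$ is the spectral gap of $\bH$. For $j=k$, the same formula holds with a single fixed operator, containing both discs, so these terms are bounded by a constant. Hence $\limsup_t|(\varphi_t(K),v)|^2\leq C/n$ by \eqref{e:average}, and $n$ is arbitrary.

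For a general hole $K$, choose a small disc $K_1$ in its interior. By \eqref{e:nested} and the first case, $\varphi_t(K)-\sigma(t)\varphi_\infty(K)$ tends to zero when paired with a vector in the range of $\cA(K\setminus K_1)$. This range is dense, and Proposition \ref{p:bound} concludes the proof.
\end{proof}

\section{The S-move and reflection positivity}\label{s:Smove}

In this section, we fix a sequence $t\to\infty$ along which $\sigma(t)$ converges, and we denote its limit by $\sigma$. All limits are taken along this sequence.

\subsection{Prepared tori}
Identify $\cyl$ with $\C\setminus\{0\}$ by $w=e^{x+{\rm i}\theta}$. For $0<r<1$, let
\[
D_+=\{|w-1|\leq r|w+1|\},\qquad D_-=-D_+,\qquad\A=\hat\C\setminus(D_+\cup D_-).
\]
Each annulus is conformal to $\A$ for some $r$, and the core of $\A$ is the imaginary axis. The discs $D_\pm$ miss the lines $\theta=\pm\pi/2$. Choose $L$ such that they lie in the interior of $\cyl_L$, and give $\hat\C$ the metric obtained by closing $\cyl_L$ with two copies of $\mathsf d$. This metric is invariant under $w\mapsto\overline w$.

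\begin{definition}[\textbf{Prepared torus}]
A prepared torus is a surface $P$ of genus one, possibly with boundary, together with two disjoint curves cutting it into surfaces $X$ and $X'$ of genus zero, and with an orientation preserving isometric embedding in $P$ of a neighbourhood of $\A\subset\hat\C$. In this neighbourhood, $X$ is required to be $\{{\rm Im}\,w\geq0\}$ and $X'$ to be $\{{\rm Im}\,w\leq0\}$. We denote by $a$ the core of $\A$, and by $b$ either of the two curves.
\end{definition}

\begin{lemma}\label{l:prepare}
1) Let $P$ have genus one, and let $a,b$ be curves meeting transversally at one point. After a Weyl transformation and isotopies of $a$ and $b$, the surface $P$ is prepared with these curves and $X'$ is an annulus.\\
2) Each double $X^\#$ as in Theorem \ref{t:positivity} is prepared, with $X'=\overline X$, after a reflection invariant Weyl transformation.
\end{lemma}
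\begin{proof}
1) Take a thin annular neighbourhood of $a$, crossed by $b$ in one arc. Map it conformally onto a model annulus, and let $\A$ be a slightly smaller model annulus. A Weyl transformation makes the map isometric near $\A$. Any two arcs joining the two boundary circles of an annulus are isotopic when their endpoints are free to move. An ambient isotopy therefore takes a thin band around $b$ to an annulus $X'$ which coincides with $\{{\rm Im}\,w\leq0\}$ near $\A$. Its complement $X$ is connected and has genus zero.

2) Take a reflection invariant annular neighbourhood of $a$. Under a conformal map onto a model annulus, the reflection becomes an anticonformal involution fixing two arcs which join the boundary circles. Composing with a rotation of the annulus, we may assume that it is $w\mapsto\overline w$ and that $X$ is the upper side. We then proceed as in 1).
\end{proof}

Weyl transformations multiply $\cA_a$ and $\cA_b$ by the same positive number, so they are harmless below.

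\subsection{Attaching a long handle}
Let $P$ be a prepared torus. Remove the two copies of $\mathsf d$ from $\A$ and glue in a flat cylinder of length $t-2L$. This replaces $\A$ by $M_t\setminus(D_+\cup D_-)$ and produces a surface $P_t$ of genus two. Let $X_t\subset P_t$ be the union of $X\setminus\A$ and of the part $\{0\leq\theta\leq\pi\}$ of $M_t\setminus(D_+\cup D_-)$. It is obtained from $X$ by joining its two distinguished boundary circles with a long strip. Define $X'_t$ in the same way from the lower half. The surfaces $X_t$ and $X'_t$ have genus one, and they meet along a single curve.

We consider two non-separating curves in $X_t$. The first is the horizontal circle $h=\{\theta=\pi/2\}$. The second, still denoted by $b$, is a curve of $X$ parallel to one of the distinguished circles, which crosses $\A$ along $\{x=0\}$. Let $h'=\{\theta=-\pi/2\}$ and $b'$ be the corresponding curves in $X'_t$. Given vectors $v,v'$ attached to the boundary circles of $P$ which lie in $X,X'$, we obtain four vectors of $\cH$,
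\[
y_h=\cA_h(X_t)[v],\quad y_b=\cA_b(X_t)[v],\quad y'_h=\cA_{h'}(X'_t)[v'],\quad y'_b=\cA_{b'}(X'_t)[v'].
\]

\begin{lemma}[\textbf{Gram matrix}]\label{l:gram}
Set $\kappa=e^{-cL/6}$, $Z_a=\cA_a(P)[v\otimes v']$ and $Z_b=\cA_b(P)[v\otimes v']$. Then
\[
e^{-ct/12}\begin{pmatrix}(y_h,y_h')&(y_h,y_b')\\(y_b,y_h')&(y_b,y_b')\end{pmatrix}\longrightarrow\kappa\begin{pmatrix}\sigma Z_a&\sigma Z_b\\ \sigma Z_b&Z_b\end{pmatrix}.
\]
\end{lemma}
\begin{proof}
We omit the vectors $v,v'$ from the notation. By Lemma \ref{l:planar}, each entry is the amplitude of $P_t$ for the planar system formed by the two corresponding curves.

For the system $b\cup b'$, add the two boundary circles of the cylinder that was glued in. They are disjoint from $b$ and $b'$. By \eqref{e:gap}, the amplitude of this cylinder times $e^{-ct/12}$ tends to $\kappa\,\Omega\otimes\Omega$. Contracting with $\Omega\otimes\Omega$ puts back the two copies of $\mathsf d$, so the limit is $\kappa Z_b$.

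For the system $h\cup b'$, choose a disc $K$ in the interior of $\cyl_L$ which misses $h$ and contains in its interior $D_+$, $D_-$ and the arc $\{x=0,\ -\pi\leq\theta\leq0\}$. It is a hole. The curve $\partial K$ cuts $P_t$ into $M_t\setminus K$ and the surface
\[
Y=(K\setminus(D_+\cup D_-))\cup(P\setminus\A),
\]
which has genus one, is independent of $t$ and contains $b'$. By Proposition \ref{p:limit},
\[
e^{-ct/12}\cA_{h\cup b'}(P_t)=\big(\varphi_t(K),\cA_{b'}(Y)\big)\longrightarrow\sigma\big(\varphi_\infty(K),\cA_{b'}(Y)\big).
\]
The complement of $Y$ in $P$ is $\cyl_L\setminus K$ closed by two copies of $\mathsf d$, and its amplitude is $\kappa^{-1}\varphi_\infty(K)$. The limit is thus $\sigma\kappa Z_b$. The system $b\cup h'$ is treated in the same way, with the two halves exchanged.

For the system $h\cup h'$, add the curve $\partial D_+$ and remove $h'$. The new system is planar, since $h$ is non-separating in $M_t\setminus K$ and $\partial D_+$ is non-separating in $Y$. The previous computation applies with $\partial D_+$ in place of $b'$. As $\partial D_+$ is isotopic to $a$ in $P$, the limit is $\sigma\kappa Z_a$.
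\end{proof}

\subsection{The Cauchy-Schwarz inequality}
For a prepared torus, set
\[
\Delta(P):=\cA_a(P)-\sigma\cA_b(P).
\]
Double $X$ along its two distinguished circles. The doubled metric is smooth near $\A$, so the Weyl transformation of Lemma \ref{l:double} can be supported away from $\A$. The double $X^\#$ is then a prepared torus with halves $X$ and $\overline X$. The same holds for $X'^{\#}$.

\begin{proposition}\label{p:CS}
Assume that $\sigma>0$. For each prepared torus and all $v,v'$, the numbers $\Delta(X^\#)[v\otimes\Theta v]$ and $\Delta(X'^{\#})[v'\otimes\Theta v']$ are non-negative, and
\[
\big|\Delta(P)[v\otimes v']\big|^2\leq C\,\Delta(X^\#)[v\otimes\Theta v]\;\Delta(X'^{\#})[v'\otimes\Theta v'],
\]
where $C>0$ depends only on the Weyl transformations.
\end{proposition}
\begin{proof}
Set $z=y_h-\sigma y_b$ and $z'=y_h'-\sigma y_b'$. By Lemma \ref{l:gram},
\[
e^{-ct/12}(z,z')\longrightarrow\kappa\big(\sigma Z_a-2\sigma^2Z_b+\sigma^2Z_b\big)=\kappa\sigma\,\Delta(P)[v\otimes v'].
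\]
The Weyl transformation which smooths the double of $X$ also smooths the double of $X_t$, and the latter double is the surface $(X^\#)_t$. Lemma \ref{l:double} and the same computation for $X^\#$ give
\[
e^{-ct/12}\|z\|^2\longrightarrow C_X\,\kappa\sigma\,\Delta(X^\#)[v\otimes\Theta v],
\]
where $C_X>0$ is the Weyl factor, which is independent of $t$. The analogous limit holds for $\|z'\|^2$. Both statements now follow, the second one from $|(z,z')|\leq\|z\|\|z'\|$.
\end{proof}

\section{Modular invariance and maximality}

\subsection{The coefficient in Cardy's formula}

\begin{proof}[Proof of Theorem \ref{t:positivity}]
Let $\sigma=\limsup_{t\to\infty}\sigma(t)$, which is finite by Proposition \ref{p:bound}. If $\sigma=0$ there is nothing to prove. Otherwise, use a sequence which realises this value in Section \ref{s:Smove}. The inequality of the theorem follows from 2) of Lemma \ref{l:prepare} and Proposition \ref{p:CS}. When $X$ is a flat cylinder, $X^\#$ is a rectangular torus of arbitrary modulus, and the inequality reads
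\begin{equation}\label{e:Zineq}
Z(4\pi^2/\beta)\geq\sigma Z(\beta)\qquad\text{for all }\beta>0.
\end{equation}
Taking $\beta=2\pi$ gives $\sigma\leq1$. Taking $\beta=t$ and using \eqref{e:sigma} gives $\sigma(t)\geq\sigma\Tr e^{-t\bH}\geq\sigma$. Hence $\sigma(t)\to\sigma$.
\end{proof}

\subsection{Independence of the decomposition}
We use the following theorem of Hatcher-Thurston \cite{HaT}, in the form given by Hatcher-Lochak-Schneps \cite{HLS}. On a compact connected oriented surface of negative Euler characteristic, any two pants decompositions are related by isotopies and by finitely many moves, each of which replaces one curve and keeps the others. In an A-move, the old and the new curve lie in a four-holed sphere cut out by the other curves. In an S-move, they lie in a one-holed torus cut out by the other curves, and they meet transversally at one point.

\begin{proof}[Proof of Theorem \ref{t:main}]
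Applying 3) to rectangular tori gives 2), and 2) implies 1) by \eqref{e:gap}. Assume 1). By Theorem \ref{t:positivity} we have $\sigma=1$. Applying \eqref{e:Zineq} to $\beta$ and to $4\pi^2/\beta$ gives 2).

We next prove \eqref{e:Smove}. Let $P$ be a one-holed torus with curves $a,b$ meeting once, and prepare it as in 1) of Lemma \ref{l:prepare}. Since $X'$ is an annulus, it is conformal to a flat cylinder, and $X'^{\#}$ is conformal to a rectangular torus. In this torus, $b$ is one of the two sides. The curve $a$ is the double of an arc joining the two boundary circles of $X'$. Such an arc can be straightened by an isotopy which moves its endpoints, so $a$ is isotopic to the other side. Consequently, for some $\beta>0$ and some Weyl factor $C>0$,
\[
\Delta(X'^{\#})=C\big(Z(4\pi^2/\beta)-Z(\beta)\big)=0.
\]
Proposition \ref{p:CS} gives $\Delta(P)[v]=0$ for all $v\in\cH$, which is \eqref{e:Smove}.

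Now consider two planar systems on a surface $\Sigma$. In genus zero, both give $\cA(\Sigma)$ by the cutting axiom. In positive genus, we may remove a small disc disjoint from both systems, so we can assume that $\chi(\Sigma)<0$. A planar system remains planar when we delete a curve bounding a disc, a curve parallel to the boundary, or one of two parallel curves. It can then be completed to a pants decomposition. By Lemma \ref{l:planar}, these operations preserve the amplitude. In an A-move, the unchanged curves already form a planar system, so the amplitude is preserved. In an S-move, it is preserved by \eqref{e:Smove} and 3) of Lemma \ref{l:planar}. This proves 3).

Finally, set $\cA(\Sigma):=\cA_{\bxi}(\Sigma)$. Any family of disjoint curves is contained in a planar system. By Lemma \ref{l:planar}, these amplitudes thus satisfy the invariance, Weyl, reflection and cutting axioms in all genera. For a non-separating curve, the trace is defined as the contraction with the amplitude of an annulus around it. The cutting axiom forces any extension to equal $\cA_{\bxi}$.
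\end{proof}

\subsection{Maximality}

\begin{proof}[Proof of Theorem \ref{t:maximal}]
Let $\Pi$ be the orthogonal projection on $\cH_1^\perp$. It commutes with $\bH$, because $\cH_1$ is invariant under $e^{-t\bH}$. By the hypothesis and Theorem \ref{t:positivity}, we have $\sigma=1$ and, along some sequence $t\to\infty$,
\[
\varepsilon(t):=e^{-ct/12}\Tr(\Pi e^{-2\pi\bH_t})\longrightarrow0.
\]
Let $v\in\cH_1^\perp$. Let $U$ be the operator given by the slab $\{|\theta|\leq\pi/4\}\subset M_t$, with a fixed interior disc $E$ removed and $v$ inserted. Consider
\[
f(t):=\Tr(U^*e^{-\pi\bH_t/2}Ue^{-\pi\bH_t/2})=\sum_{i,j}|U_{ij}|^2e^{-\pi(\lambda_i+\lambda_j)/2},
\]
computed in an orthonormal eigenbasis adapted to $\cH_1\oplus\cH_1^\perp$. This is the amplitude of $M_t$ with two discs removed, $E$ and its mirror image across $\theta=\pi/2$, and both lie in one hole. By \eqref{e:nested} and Proposition \ref{p:limit}, $e^{-ct/12}f(t)$ tends to a positive multiple of the amplitude of the sphere $\mathsf d\cup\cyl_L\cup\mathsf d$ with the same insertions. By Lemma \ref{l:double}, this amplitude is $\|\cA(S\setminus E)[v]\|^2$, where $S$ is the half $\{|\theta|\leq\pi/2\}$ of the sphere.

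On the other hand, $U_{ij}=0$ when both basis vectors lie in $\cH_1$, since $\cH_1$ is a subtheory and $v\perp\cH_1$. By the Cauchy-Schwarz inequality, the terms of $f(t)$ whose $i$-th vector lies in $\cH_1^\perp$ have a sum at most
\[
\Tr(\Pi e^{-\pi\bH_t}UU^*)^{1/2}\Tr(e^{-\pi\bH_t}U^*U)^{1/2}
\leq\Tr(\Pi e^{-2\pi\bH_t})^{1/4}\Tr\big((UU^*)^2\big)^{1/4}\Tr(e^{-\pi\bH_t}U^*U)^{1/2}.
\]
The last two traces are amplitudes $\cA_h$ of $M_t$ with four and two fixed discs removed. In each case these discs lie in one hole, so the traces are at most $Ce^{ct/12}$ by \eqref{e:nested} and Proposition \ref{p:bound}. The terms whose $j$-th vector lies in $\cH_1^\perp$ are bounded in the same way. Thus $e^{-ct/12}f(t)\leq C\varepsilon(t)^{1/4}$, and $\cA(S\setminus E)[v]=0$. Since $S\setminus E$ is an annulus, $v=0$.
\end{proof}

\end{document}
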